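\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\Crit}{\operatorname{Crit}}

\title{Hypothesis $K^*$ and the mean values of Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjectured upper bound for all moments of the Weyl sum attached to a system of integer polynomials in one variable. For a single $k$-th power this is Hooley's Hypothesis $K^*$. It gives the Hardy--Littlewood asymptotic formula in Waring's problem with $2k+1$ summands.

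The arithmetic input is Vojta's height inequality, which we quote from a recent preprint of OpenAI. We show that it turns any bound for the dimension of the space of solutions over function fields into a bound for the number of integer solutions, and we prove the required dimension bound.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hypothesis $K^*$}
Let $r_{s,k}(n)$ be the number of representations of $n$ as a sum of $s$ positive $k$-th powers. The function $r_{k,k}$ is bounded on average, and Hardy and Littlewood \cite{HL} proposed, as their Hypothesis $K$, that $r_{k,k}(n)\ll n^\eps$ for every $n$. Mahler \cite{Mahler} showed that this is false for cubes. For Waring's problem it is enough to have the estimate in mean square,
\begin{equation}\label{eq:Kstar}
\sum_{n\le N} r_{k,k}(n)^2\ll N^{1+\eps},
\end{equation}
which Hooley \cite{Hooley} named Hypothesis $K^*$. It says that the equation
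\[
x_1^k+\dots+x_k^k=y_1^k+\dots+y_k^k
\]
has $O(P^{k+\eps})$ solutions in positive integers up to $P$.

For $k=2$ this follows from the divisor bound. To our knowledge it has remained open for every $k\ge3$. For cubes, Hua's lemma gives $P^{7/2+\eps}$, while Hooley \cite{Hooley} and Heath-Brown \cite{HB98} reached $P^{3+\eps}$ assuming the Riemann Hypothesis and other analytic properties of certain Hasse--Weil $L$-functions.

\subsection{Mean values of Weyl sums}
Hypothesis $K^*$ is one case of a general conjecture. Let $\varphi_1,\dots,\varphi_t\in\Z[x]$ have degrees $1\le k_1<\dots<k_t$, and put
\[
k=k_t,\qquad \kappa=k_1+\dots+k_t .
\]
Any system which is linearly independent modulo constants can be brought to this form by taking linear combinations. Set
\[
J_s(P)=\int_{[0,1]^t}\Big|\sum_{1\le x\le P}e\big(\alpha_1\varphi_1(x)+\dots+\alpha_t\varphi_t(x)\big)\Big|^{2s}\,d\alpha .
\]
The diagonal solutions and a neighbourhood of $\alpha=0$ show that $J_s(P)\gg P^s+P^{2s-\kappa}$ for $s\ge1$. The ``main conjecture'' asserts that this is the truth up to a factor $P^\eps$.

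For the system $x,x^2,\dots,x^k$ this is Vinogradov's mean value theorem, in the form proved by Wooley \cite{W16,W19} and by Bourgain, Demeter and Guth \cite{BDG}. For a general system, Wooley \cite{W19} obtained the conjectured bound when $s\le t(t+1)/2$. As soon as a degree is missing, this range stops short of the critical value $s=\kappa$. For instance, for the pair $x,x^3$ the eighth moment should be $O(P^{4+\eps})$, and the bound in \cite{W15} is $O(P^{13/3+\eps})$.

We obtain the conjecture for all systems and all moments.

\begin{theorem}\label{thm:main}
For every real $s>0$ and every $\eps>0$,
\[
J_s(P)\ll P^{s+\eps}+P^{2s-\kappa+\eps},
\]
where the implied constant depends on $s$, $\eps$ and the polynomials.
\end{theorem}

\begin{remark}
The proof uses Vojta's height inequality, stated below as Theorem~\ref{thm:vojta}. This was proved in a preprint of December 2026 \cite{OAI}, which comes with a Lean formalization. We quote it and have not checked its proof. A reader who prefers not to rely on \cite{OAI} should regard Theorem~\ref{thm:main}, Corollary~\ref{cor:waring} and Theorem~\ref{thm:transfer} as consequences of Vojta's conjecture. Theorem~\ref{thm:dim} does not depend on it.
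\end{remark}

\subsection{Waring's problem}
The asymptotic formula for $r_{s,k}(n)$ is known for $s\ge k^2-k+O(\sqrt k)$, by Bourgain \cite{Bourgain} and Wooley \cite{W19}. Mere solubility requires fewer summands. Let $G(k)$ be the least $s$ such that all large integers are sums of at most $s$ positive $k$-th powers. Chow and Dietmann \cite{CD} recently bounded $G(k)$ linearly in $k$; see also Davidson \cite{Davidson}. Theorem~\ref{thm:main} gives a linear range for the asymptotic formula itself.

\begin{corollary}\label{cor:waring}
Let $k\ge3$.
\begin{enumerate}
\item Hypothesis $K^*$ holds, and $\gg N^{1-\eps}$ of the integers up to $N$ are sums of $k$ positive $k$-th powers.
\item For $s\ge 2k+1$ there is $\delta>0$ such that
\[
r_{s,k}(n)=\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\,\mathfrak S_{s,k}(n)\,n^{s/k-1}+O(n^{s/k-1-\delta}),
\]
where $\mathfrak S_{s,k}$ is the usual singular series.
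\item If $k$ is a power of $2$ then $G(k)=4k$. Otherwise $G(k)\le 2k+1$.
\end{enumerate}
\end{corollary}

\subsection{Solutions over function fields}
Let $F$ be a finite system of polynomials in $\Z[x_1,\dots,x_n]$. Given a smooth projective curve $C$ over an algebraically closed field and an effective divisor $E$ on $C$, let
\[
\cM_F(C,E)=\{x\in H^0(C,E)^n: F(x)=0\}.
\]
This is the algebraic set of solutions in rational functions whose poles are bounded by $E$. We derive Theorem~\ref{thm:main} from two statements about its dimension.

\begin{theorem}\label{thm:dim}
Let $F$ be the system
\begin{equation}\label{eq:system}
\sum_{i=1}^{\kappa}\big(\varphi_j(x_i)-\varphi_j(y_i)\big)=0,\qquad 1\le j\le t .
\end{equation}
Suppose that the characteristic $p$ exceeds $k$ and divides none of the leading coefficients of the $\varphi_j$. Then for all $C$ and $E$,
\[
\dim\cM_F(C,E)\le \kappa(\deg E+2)+O_\kappa\Big(\frac{\deg E+1}{\log p}\Big).
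\]
\end{theorem}

\begin{theorem}\label{thm:transfer}
Let $F$ be any system and let $a\ge0$. Suppose that for every $\delta>0$, every sufficiently large prime $p$ and every curve $C$ over $\overline{\F}_p$,
\begin{equation}\label{eq:hyp}
\dim\cM_F(C,E)\le (a+\delta)\deg E+O_C(1)\qquad\text{for all } E\ge0 .
\end{equation}
Then $F(x)=0$ has $O(P^{a+\eps})$ solutions in $\Z^n\cap[-P,P]^n$.
\end{theorem}

No exceptional set is removed in Theorem~\ref{thm:transfer}, and the variety $F=0$ may be singular or reducible.

For a single power over $\F_q[T]$, Sawin \cite{Sawin} related Waring's problem to the dimension of a singular locus, and Hase-Liu \cite{HaseLiu} obtained the asymptotic formula beyond twice the degree. We therefore claim no novelty for Theorem~\ref{thm:dim} in the case of one power on the projective line. Our argument also works with singular loci, and treats systems on arbitrary curves.

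\subsection{About the proofs}
If there are $P^\theta$ solutions, the pigeonhole principle produces many which lie in one residue class to a modulus of size almost $P^\theta$. Vojta's inequality, on the other hand, makes solutions repel each other. This repulsion was used by McKinnon \cite{McKinnon} to count points on K3 surfaces, and recently by Radomskii \cite{Rad} for lattice points on short arcs. Congruences are measured by heights on a blow-up, as in Silverman \cite{Silverman}.

Two difficulties arise. The first is that Vojta's inequality has an unknown exceptional set, which a residue class must escape. In \S\ref{sec:classes} we take the modulus to be a product of many small primes and show, using the Loomis--Whitney inequality, that a suitable class survives the removal of a few of them. The second is that induction on the dimension leads to unknown subvarieties, whose canonical classes must be bounded from below. In \S\ref{sec:repulsion} we deduce such a bound from \eqref{eq:hyp} by Mori's use of the Frobenius map \cite{Mori}. A related connection between spaces of curves and Fujita invariants of subvarieties is studied by Jovinelly, Lehmann and Riedl \cite{JLR}.

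The proof of Theorem~\ref{thm:dim}, in \S\ref{sec:dim}, is independent of the rest. The results are assembled in \S\ref{sec:end}.

\subsection{Notation}
We write $e(z)=e^{2\pi iz}$. The symbols $\ll$ and $O$ have their usual meaning, and implied constants never depend on $P$. Curves are smooth, projective and connected unless we say otherwise. The degree of an algebraic set is the sum of the degrees of its components. We use B\'ezout's inequality in this form, together with the fact that linear projection does not increase the degree; see \cite{Heintz}.

\section{The dimension of the space of solutions}\label{sec:dim}

In this section $\F$ is algebraically closed of characteristic $p$, with $p$ as in Theorem~\ref{thm:dim}. Fix $C$ and $E$, and put $e=\deg E$,
\[
U=H^0(C,E),\qquad T=\bigoplus_{j=1}^t H^0(C,k_jE).
\]
Then $r=\dim U\le e+1$ and $\tau=\dim T\le\kappa(e+1)$. We have a polynomial map $\varphi:U\to T$, given by $\varphi(x)=(\varphi_j(x))_j$. The three lemmas below will also be applied over algebraically closed extensions of $\F$.

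\subsection{Inseparability}
Generic smoothness fails in characteristic $p$, but B\'ezout's inequality limits the failure.

\begin{lemma}\label{lem:insep}
Let $Z$ be an irreducible variety in affine space, and let $\psi$ be a map on $Z$ given by polynomials of degree at most $k$. At a general point of $Z$,
\[
\operatorname{rank}d\psi\ge\dim\psi(Z)-\frac{\log(k^{\dim Z}\deg Z)}{\log p}.
\]
\end{lemma}

\begin{proof}
Let $z=\dim Z$ and $w=\dim\psi(Z)$. Choose a transcendence basis $y_1,\dots,y_z$ of $\mathcal K=\F(Z)$ in which $y_1,\dots,y_w$ are components of $\psi$ and the others are coordinates. Put $\mathcal K_0=\F(y_1,\dots,y_z)$ and $m=\dim_{\mathcal K}\Omega_{\mathcal K/\mathcal K_0}$. Then
\[
p^m=[\mathcal K:\mathcal K_0\mathcal K^p]\le[\mathcal K:\mathcal K_0]\le k^z\deg Z .
\]
The $dy_i$ span a subspace of codimension $m$ in the $z$-dimensional space $\Omega_{\mathcal K/\F}$. Hence $dy_1,\dots,dy_w$ span a space of dimension at least $w-m$.
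\end{proof}

\subsection{The span of a family of powers}
The next argument is of the kind used for order sequences in \cite{SV}.

\begin{lemma}\label{lem:powers}
Let $1\le d<p$, and let $\Gamma\subset U$ be a closed cone of dimension $\sigma\ge1$. The span $W$ of $\{x^d:x\in\Gamma\}$ satisfies
\[
\dim W\ge d\,(\sigma-1-de/p).
\]
\end{lemma}

\begin{proof}
Fix $z\in\F(C)$ with $dz\ne0$, and put $\partial=d/dz$. We choose distinct points $c_1,\dots,c_{\sigma-1}$ of $C$ in turn, outside $E$ and such that $z-z(c_i)$ is a local parameter. Let $W_0=W$, and let $W_i$ consist of the elements of $W$ which vanish to order at least $d$ at $c_1,\dots,c_i$.

To choose $c_i$, regard $1,\partial,\partial^2,\dots$ as elements of the $\F(C)$-vector space $\operatorname{Hom}_\F(W_{i-1},\F(C))$. There are two cases.

(a) The elements $1,\partial,\dots,\partial^{d-1}$ are independent. Then they give $d$ independent functionals on $W_{i-1}$ at all but finitely many points. Taking such a point as $c_i$, we get $\dim W_i=\dim W_{i-1}-d$.

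(b) Some $\partial^\rho$ with $\rho<d$ is a combination of $1,\dots,\partial^{\rho-1}$. By differentiating, the same holds for every $\partial^j$. Take $c_i$ to be a point where the coefficients in these relations, for $j<p$, are regular. Then each $w\in W_i$ has $\partial^jw(c_i)=0$ for all $j<p$, so it vanishes to order at least $p$ at $c_i$.

Since $\Gamma$ is a cone of dimension $\sigma$, it contains some $x\neq0$ which vanishes at all the $c_i$. The function $x^d$ belongs to every $W_i$ and has at most $de$ zeros. So case (b) occurs at most $de/p$ times, and case (a) occurs at least $\sigma-1-de/p$ times.
\end{proof}

\begin{lemma}\label{lem:span}
Let $Z\subset U$ be closed of dimension $\sigma\ge0$. The $\beta\in T^*$ for which $\beta\circ\varphi$ is constant on $Z$ form a subspace of codimension at least $\kappa(\sigma-1-ke/p)$.
\end{lemma}

\begin{proof}
We may assume $\sigma\ge1$. The leading forms of the polynomials vanishing on $Z$ define a cone $\Gamma$ of dimension $\sigma$. Let $W^{(j)}$ be the span of $\{x^{k_j}:x\in\Gamma\}$.

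Suppose that $\beta=(\beta_1,\dots,\beta_j,0,\dots,0)$ and that $\beta\circ\varphi$ is constant on $Z$. This polynomial has degree at most $k_j$, and its part of degree $k_j$ is a nonzero multiple of $\beta_j(x^{k_j})$. That part vanishes on $\Gamma$, so $\beta_j$ annihilates $W^{(j)}$. Filtering by $j$, we find that the codimension in question is at least $\sum_j\dim W^{(j)}$. Now apply Lemma~\ref{lem:powers}.
\end{proof}

\subsection{Critical points}
For $\alpha\in T^*$ let $\Crit(\alpha)\subset U$ be the set of critical points of $\alpha\circ\varphi$. Thus $x\in\Crit(\alpha)$ means that
\begin{equation}\label{eq:crit}
\alpha(\varphi'(x)\eta)=0\quad\text{for all }\eta\in U,
\end{equation}
where $\varphi'(x)\eta=(\varphi_j'(x)\eta)_j\in T$. Put
\[
\cI=\{(\alpha,x_1,\dots,x_\kappa)\in T^*\times U^\kappa: x_i\in\Crit(\alpha)\text{ for all }i\}.
\]

\begin{proposition}\label{prop:crit}
We have $\dim\cI\le\tau+\kappa+O_\kappa((e+1)/\log p)$.
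\end{proposition}

\begin{proof}
Let $\cI_0$ be a component of $\cI$, and let $A\subset T^*$ be the closure of its projection. Let $\alpha$ be the generic point of $A$, viewed as a point over an algebraic closure of $\F(A)$, and put $\sigma=\dim\Crit(\alpha)$. Then
\begin{equation}\label{eq:I0}
\dim\cI_0\le\dim A+\kappa\sigma .
\end{equation}
Choose a component $\cJ$ of the subset of $A\times U$ defined by \eqref{eq:crit}, which dominates $A$ with fibre dimension $\sigma$. Let $Z$ be a reduced component of its fibre over $\alpha$.

Condition \eqref{eq:crit} consists of $r$ equations of degree at most $k$ in $(\alpha,x)$. Hence $\deg A\le k^{\kappa r}$, and both $\cJ$ and $Z$ have degree at most $k^{(\kappa+1)r}$. Their dimensions are at most $\tau+r$. So for either variety the loss in Lemma~\ref{lem:insep} is at most
\[
m=(2\kappa+2)(e+1)\frac{\log k}{\log p}.
\]

Let $x$ be a general point of $Z$. Differentiating \eqref{eq:crit} shows that each tangent vector $(\beta,\xi)$ to $\cJ$ at $(\alpha,x)$ satisfies
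\begin{equation}\label{eq:tangent}
\beta(\varphi'(x)\eta)+\alpha(\varphi''(x)\xi\eta)=0\quad\text{for all }\eta\in U .
\end{equation}
If $\eta$ is tangent to $Z$, then $(0,\eta)$ is tangent to $\cJ$. Applying \eqref{eq:tangent} to this vector gives $\alpha(\varphi''(x)\eta\xi)=0$ for every $\xi\in U$. Therefore
\begin{equation}\label{eq:orth}
\beta(\varphi'(x)\eta)=0\quad\text{whenever }(\beta,\xi)\in T_{(\alpha,x)}\cJ\text{ and }\eta\in T_xZ .
\end{equation}

By Lemma~\ref{lem:insep}, applied to the projection $\cJ\to A$, the vectors $\beta$ occurring here fill a subspace of codimension at most $m$ in $T_\alpha A\subset T^*$. Consider the map
\[
\psi:Z\to(T_\alpha A)^*,\qquad \psi(x)(\beta)=\beta(\varphi(x)).
\]
By \eqref{eq:orth} its differential has rank at most $m$ at a general point. A second use of Lemma~\ref{lem:insep} gives $\dim\psi(Z)\le2m$, so $\psi$ has a fibre $Z'$ of dimension at least $\sigma-2m$.

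For every $\beta\in T_\alpha A$, the function $\beta\circ\varphi$ is constant on $Z'$. Lemma~\ref{lem:span} now yields
\[
\dim A\le\tau-\kappa(\sigma-2m-1-ke/p).
\]
Together with \eqref{eq:I0}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dim}}
Define $\Phi:U^\kappa\to T$ by $\Phi(x)=\sum_i\varphi(x_i)$. Then $\cM_F(C,E)$ is the set of pairs $(x,y)$ with $\Phi(x)=\Phi(y)$, and $\cI$ is the set of pairs $(\alpha,x)$ with $\alpha\circ d\Phi_x=0$.

Let $\cM_0$ be a component of $\cM_F(C,E)$. Let $Z_1,Z_2\subset U^\kappa$ be the closures of its two projections, and let $Z_0\subset T$ be the closure of their common image. With $f_i=\dim Z_i-\dim Z_0$, we have
\[
\dim\cM_0\le\dim Z_0+f_1+f_2=\tfrac12\sum_{i=1,2}(\dim Z_i+f_i).
\]
Each $x\in Z_i$ lies on a fibre of $\Phi$ of local dimension at least $f_i$, so $d\Phi_x$ has rank at most $\kappa r-f_i$. The fibre of $\cI$ over $x$ therefore has dimension at least $\tau-\kappa r+f_i$. It follows that
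\[
\dim Z_i+f_i\le\kappa r+\dim\cI-\tau .
\]
The theorem follows from Proposition~\ref{prop:crit} and the bound $r\le e+1$. \qed

\section{Repulsion of congruent solutions}\label{sec:repulsion}

\subsection{Arithmetic background}
For a divisor $D$ on a smooth projective variety over $\Q$, let $h_D$ be a logarithmic Weil height, and let $N_D$ be the sum of its local heights at the finite places. We use the following form of Vojta's inequality.

\begin{theorem}[{\cite[Theorem A]{OAI}}]\label{thm:vojta}
Let $W$ be a smooth projective variety over $\Q$, let $D$ be a simple normal crossings divisor and $H$ a big divisor on $W$, and let $\eps>0$. There is a proper closed subset $Z\subset W$, containing $D$, such that
\[
h_{K_W+D}(y)\le N_D(y)+\eps h_H(y)+O(1)
\]
for all $y\in W(\Q)$ outside $Z$.
\end{theorem}

The cited result is stronger: it has the truncated counting function of \cite[Conjecture 2.3]{Vojta} in place of $N_D$.

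In this section and the next, $F$ and $a$ satisfy \eqref{eq:hyp}, and $X\subset\A^n$ is the zero set of $F$. Here $Y$ denotes a geometrically irreducible closed subvariety of $\A^N\times X^L$, defined over $\Q$ and of positive dimension.

A \emph{model} of $Y$ is a smooth projective variety $\overline Y$ with a birational morphism onto the closure of $Y$ in $\mathbb P^{N+nL}$, such that the pullback $H$ of the hyperplane at infinity has simple normal crossings support $D$. The divisor $H$ is big.

\subsection{A lower bound for the canonical class}

\begin{proposition}\label{prop:psef}
On any model of $Y$, the divisor $K_{\overline Y}+D+(N+La)H$ is pseudo-effective.
\end{proposition}

\begin{proof}
Let $Y_0\subset\overline Y\setminus D$ be a dense open set which maps isomorphically onto an open subset of $Y$. By \cite[Theorem 0.2]{BDPP}, a divisor is pseudo-effective if it has nonnegative degree on the members of every covering family of curves. So it suffices to show that
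\begin{equation}\label{eq:curve}
-(K_{\overline Y}+D)\cdot f\le (N+La)\,H\cdot f
\end{equation}
for every map $f:C\to\overline Y$ from a complex curve whose image meets $Y_0$.

Fix $\delta>0$. Spread out all the data over a finitely generated ring, and specialize to a finite field whose characteristic $p$ is large enough for \eqref{eq:hyp}. This does not change the degrees in \eqref{eq:curve}. We keep the same notation over $\overline\F_p$, and let $g$ be the genus of $C$.

The scheme of maps $C\to\overline Y$ has dimension at least $-K_{\overline Y}\cdot f+(1-g)\dim Y$ at $f$, by \cite[Theorem II.1.2]{Kollar}. Write $D=\sum D_i$. The finite scheme $f^*D_i$ has length $D_i\cdot f$, and asking that a map send it into $D_i$ imposes that many equations near $f$. Hence there is a family of maps $f'$, containing $f$ and of dimension at least
\[
-(K_{\overline Y}+D)\cdot f+(1-g)\dim Y,
\]
whose members meet $Y_0$ and satisfy $f'^*D_i\ge f^*D_i$ for all $i$.

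Degrees are locally constant, so we may assume $f'^*D_i=f^*D_i$. Thus $f'^*H=E$, where $E=f^*H$. The affine coordinates of $f'$ then give a point of $H^0(C,E)^N\times\cM_F(C,E)^L$, which depends algebraically on $f'$ and determines it. By \eqref{eq:hyp},
\[
-(K_{\overline Y}+D)\cdot f\le\big(N+L(a+\delta)\big)H\cdot f+O(1),
\]
with an implied constant independent of $f$.

Apply this to the composite of $f$ with a high power of the Frobenius endomorphism of $C$. Both sides are multiplied by the degree of that power, apart from the term $O(1)$, which therefore disappears in the limit. Letting $\delta\to0$ gives \eqref{eq:curve}.
\end{proof}

\subsection{The repulsion inequality}

\begin{proposition}\label{prop:repel}
Let $L\ge3$, and let $G,g_1,\dots,g_{L-1}$ be integer polynomials on $\A^{N+nL}$. Suppose that $Y^\circ=Y\cap\{G\neq0\}$ is smooth, and that the $g_l$ cut out a nonempty smooth subscheme $\Delta\subset Y^\circ$ of codimension $L-1$.

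Then there is a proper closed subset $Z\subset Y$ with the following property. Let $y\in Y\setminus Z$ have integer coordinates in $[-P,P]$, where $P\ge1$. If $q$ is squarefree, is coprime to $G(y)$, and divides every $g_l(y)$, then
\[
(L-2)\log q\le(N+La+1)\log P+O(1).
\]
\end{proposition}

\begin{proof}
By resolution of singularities, choose a model $\overline Y$ which is an isomorphism over $Y^\circ$. Choose a second model $\widetilde Y$, with a morphism $\pi:\widetilde Y\to\overline Y$ which over $Y^\circ$ is the blow-up of $\Delta$. Let $\widetilde D$ be the support of $\pi^*H$, and let $\Xi$ be the closure of the exceptional divisor over $\Delta$.

The logarithmic ramification divisor of $\pi$ is effective, and over $Y^\circ$ it equals $(L-2)\Xi$. Hence
\begin{equation}\label{eq:ram}
K_{\widetilde Y}+\widetilde D\sim\pi^*(K_{\overline Y}+D)+(L-2)\Xi+(\text{an effective divisor}).
\end{equation}
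We estimate the heights of these divisors at $y$. Each estimate is valid outside a proper closed subset which does not depend on $P$ or $q$.

Since $y$ is integral, $N_{\widetilde D}(y)=O(1)$ and $h_H(y)\le\log P+O(1)$. Theorem~\ref{thm:vojta} gives
\[
h_{K_{\widetilde Y}+\widetilde D}(y)\le\tfrac12\log P+O(1).
\]

Choose a rational number $a'$ with $0<a'-(N+La)<\frac12$. By Proposition~\ref{prop:psef} the divisor $K_{\overline Y}+D+a'H$ is big, so some positive multiple of it is linearly equivalent to an effective divisor. Therefore
\[
h_{K_{\overline Y}+D}(y)\ge-(N+La+\tfrac12)\log P-O(1).
\]

Finally, after inverting a fixed integer $M$, our description of $\widetilde Y$ over $Y^\circ$ holds over $\Z[1/M]$. For a prime $p\nmid MG(y)$, the local height of $y$ with respect to $\Xi$ is then $\min_l\operatorname{ord}_p(g_l(y))\log p$. The remaining local heights contribute at least $-O(1)$ in total, so
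\[
h_\Xi(y)\ge\log q-O(1).
\]
Inserting these three estimates in \eqref{eq:ram} completes the proof.
\end{proof}

\section{Residue classes in general position}\label{sec:classes}

\subsection{A lemma on spans}
The following lemma will produce a residue class which avoids the exceptional set of Proposition~\ref{prop:repel}.

\begin{lemma}\label{lem:classes}
Let $q=p_1\cdots p_J$ be a product of distinct primes, and let $S$ be a set of integers which meets at least $\omega q$ classes modulo $q$, where $\omega>0$. Let $w$ be a map from $S$ to a vector space of dimension at most $R\le J-2$.

Then there are a divisor $q'$ of $q$ with at least $J-R$ prime factors, and a subspace $W$, such that at least $(2^{-J}\omega)^Jq'$ classes modulo $q'$ meet $S$ in a nonempty set whose image under $w$ spans $W$.
\end{lemma}

\begin{proof}
For a class $c$ modulo $q$ which meets $S$, and for $I\subset\{1,\dots,J\}$, let
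\[
W_I(c)=\operatorname{span}\{w(u):u\in S,\ u\equiv c\bmod p_i\text{ for all }i\in I\}.
\]
Removing an index from $I$ can only enlarge this space. Start with the full index set, and remove an index whenever doing so enlarges the space strictly. After at most $R$ steps we reach a set $I$, with $\#I\ge J-R$, for which
\begin{equation}\label{eq:stable}
W_{I\setminus\{i\}}(c)=W_I(c)\quad\text{for all }i\in I .
\end{equation}
One set $I$ serves for at least $2^{-J}\omega q$ classes $c$. Put $m=\#I\ge2$ and $q'=\prod_{i\in I}p_i$. The reductions of these classes form a subset $\Omega$ of $\prod_{i\in I}\Z/p_i\Z$ of density at least $2^{-J}\omega$.

Partition $\Omega$ into sets $\Omega_W$ according to the value $W$ of $W_I(c)$. Let $\pi_i$ forget the $i$-th coordinate, and let $\mu$ denote density. By \eqref{eq:stable}, for each $i$ the sets $\pi_i\Omega_W$ are pairwise disjoint. The Loomis--Whitney inequality \cite{LW} gives
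\[
\mu(\Omega_W)^{1-1/m}\le\prod_{i\in I}\mu(\pi_i\Omega_W)^{1/m}\le\frac1m\sum_{i\in I}\mu(\pi_i\Omega_W).
\]
Summing over $W$, we obtain $\sum_W\mu(\Omega_W)^{1-1/m}\le1$. Hence
\[
2^{-J}\omega\le\sum_W\mu(\Omega_W)\le\max_W\mu(\Omega_W)^{1/m},
\]
which gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:transfer}}
We prove by induction on $v$ that every algebraic subset of $X$ over $\overline\Q$, of dimension at most $v$ and degree at most $d_0$, contains $O_{d_0,\eps}(P^{a+\eps})$ integer points of $[-P,P]^n$. The case $v=0$ is clear, and the case $v=\dim X$ is the theorem.

Suppose that the assertion holds for $v-1$ but fails for $v$. Then there are $\theta>a$, an unbounded sequence of integers $P$, and irreducible varieties $V_P\subset X$ of dimension $v$ and degree at most $d_0$, such that
\[
S_P=V_P\cap\Z^n\cap[-P,P]^n\qquad\text{has}\qquad\#S_P\ge2P^\theta .
\]
Put $\eps=(\theta-a)/3$. The induction hypothesis and B\'ezout's inequality give:
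\begin{equation}\label{eq:few}
\begin{gathered}
\text{a polynomial of degree at most $d$ which is not identically zero}\\
\text{on $V_P$ vanishes at $O_d(P^{a+\eps})$ points of $S_P$.}
\end{gathered}
\end{equation}
From now on $P$ is a sufficiently large member of the sequence.

\smallskip
\emph{Step 1: placing the $V_P$ in a family.}
The variety $V_P$ is the zero set of the polynomials of degree at most $d_0$ which vanish on it \cite[Proposition 3]{Heintz}. By \eqref{eq:few}, these are exactly the ones which vanish on $S_P$. By Cramer's rule, they are spanned by boundedly many integer polynomials with coefficients of size $P^{O(1)}$.

Write these coefficients in base $P$, with signed digits, and let $b_P$ be the list consisting of $P$ and all the digits. Then $b_P\in\Z^N\cap[-P,P]^N$, where $N$ depends only on $n$ and $d_0$. Moreover, $V_P$ is the fibre over $b_P$ of a fixed closed subset of $\A^N\times\A^n$ defined over $\Q$. There is also a fixed integer polynomial $\ell(b,x)$ with
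\[
\ell(b_P,x)=x_1+3Px_2+\dots+(3P)^{n-1}x_n .
\]
This function of $x$ is injective on $S_P$.

Let $B\subset\A^N$ be a minimal closed set containing infinitely many $b_P$, and pass to that subsequence. Then $B$ is geometrically irreducible and defined over $\Q$, and every dense open subset of $B$ contains $b_P$ for all large $P$. By constructibility \cite[9.7.7]{EGA}, the generic fibre of our family over $B$ is geometrically irreducible. Let $\cV$ be its closure, with the reduced structure. For large $P$ the fibre of $\cV$ over $b_P$ is $V_P$. These fibres are dense in $\cV$, so $\cV\subset B\times X$.

Since $\ell$ is not constant on $V_P$, the map $(b,\ell):\cV\to B\times\A^1$ is dominant. By generic smoothness there is an integer polynomial $G_0(b,x)$, not identically zero on $\cV$, such that $\cV^\circ=\cV\cap\{G_0\ne0\}$ is smooth over $B\times\A^1$ and lies over the smooth locus of $B$. For large $P$, the polynomial $G_0(b_P,\cdot)$ is not identically zero on $V_P$. We discard its zeros from $S_P$. By \eqref{eq:few}, at least $P^\theta$ points remain.

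\smallskip
\emph{Step 2: the exceptional polynomial.}
Choose $L\ge3$ so large that
\begin{equation}\label{eq:L}
(L-2)(a+2\eps)>N+La+1 .
\end{equation}
Let $Y^\circ$ be the $L$-fold fibre product of $\cV^\circ$ over $B$, and let $Y$ be its closure in $\A^N\times X^L$. We write its points as $(b,x^{(1)},\dots,x^{(L)})$. The variety $Y^\circ$ is smooth over $B$ with geometrically irreducible generic fibre, so $Y$ is geometrically irreducible. Also $Y^\circ$ is smooth over $B\times\A^L$. Thus Proposition~\ref{prop:repel} applies with
\[
G=\prod_{l=1}^L G_0(b,x^{(l)}),\qquad g_l=\ell(b,x^{(l)})-\ell(b,x^{(L)}).
\]
Choose a polynomial $\Psi$ which vanishes on the resulting set $Z$ but not on $Y$, and let $d$ be its degree. For large $P$, the polynomial $\Psi(b_P,\cdot)$ is not identically zero on $V_P^L$.

\smallskip
\emph{Step 3: choosing the modulus.}
Put $R=\binom{n+d}{n}$. Fix $J\ge R+2$ with $R\theta/J\le\eps$, and let $Q=P^{\theta/J}$. Let $q$ be the product of $J$ distinct primes chosen uniformly at random from $[Q,2Q]$.

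For distinct $x,x'\in S_P$, the integers $G_0(b_P,x)$ and $\ell(b_P,x)-\ell(b_P,x')$ are nonzero and of size $P^{O(1)}$. Each therefore has $O(1)$ prime factors in $[Q,2Q]$. As in Gallagher's larger sieve \cite{Gallagher}, the expected number of pairs in $S_P^2$ whose values of $\ell$ agree modulo $q$ is
\[
\ll\#S_P+(\#S_P)^2\Big(\frac{\log P}{Q}\Big)^J\ll(\#S_P)^2\Big(\frac{\log P}{Q}\Big)^J .
\]
The expected proportion of $x\in S_P$ for which $G_0(b_P,x)$ is not coprime to $q$ tends to zero.

By Markov's inequality we may fix $q$ so that this bound for the number of pairs holds, and so that the set $S'$ of $x\in S_P$ with $\gcd(q,G_0(b_P,x))=1$ has at least $\#S_P/2$ elements. By Cauchy--Schwarz, the values of $\ell$ on $S'$ meet $\gg(\log P)^{-J}q$ classes modulo $q$.

\smallskip
\emph{Step 4: choosing the class.}
Let $\Pi$ be the space of restrictions to $V_P$ of polynomials of degree at most $d$. Identify $S'$ with a set of integers by means of $\ell$, and let $w(x)\in\Pi^*$ be evaluation at $x$. Lemma~\ref{lem:classes} gives a divisor
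\[
q'\ge Q^{J-R}\ge P^{a+2\eps}
\]
of $q$, and a subspace $W\subset\Pi^*$ which is spanned by each of $\gg(\log P)^{-J^2}q'$ classes modulo $q'$.

If $W\ne\Pi^*$, some nonzero element of $\Pi$ vanishes at all points of $S'$ in these classes. This contradicts \eqref{eq:few}. So $W=\Pi^*$, and there is a set $S''\subset S'$ on which $\ell$ is constant modulo $q'$ and on which no nonzero element of $\Pi$ vanishes identically.

Start from a point of $V_P^L$ where $\Psi(b_P,\cdot)\neq0$. We can replace its $L$ entries one at a time by points of $S''$, keeping $\Psi$ nonzero. This gives an integer point
\[
y=(b_P,x^{(1)},\dots,x^{(L)})\in Y\setminus Z
\]
with coordinates in $[-P,P]$, such that $q'$ is coprime to $G(y)$ and divides every $g_l(y)$. Proposition~\ref{prop:repel} yields
\[
(L-2)(a+2\eps)\log P\le(N+La+1)\log P+O(1).
\]
For large $P$ this contradicts \eqref{eq:L}, and the induction is complete. \qed

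\section{Mean values and Waring's problem}\label{sec:end}

\subsection{Proof of Theorem~\ref{thm:main}}
By Theorem~\ref{thm:dim}, the system \eqref{eq:system} satisfies \eqref{eq:hyp} with $a=\kappa$. By orthogonality, $J_\kappa(P)$ counts its solutions in $[1,P]^{2\kappa}$. Theorem~\ref{thm:transfer} therefore gives
\[
J_\kappa(P)\ll P^{\kappa+\eps}.
\]
For $s\le\kappa$, H\"older's inequality gives $J_s(P)\le J_\kappa(P)^{s/\kappa}$. For $s\ge\kappa$, the trivial bound for the Weyl sum gives $J_s(P)\le P^{2s-2\kappa}J_\kappa(P)$. \qed

\subsection{Proof of Corollary~\ref{cor:waring}}
Take $t=1$ and $\varphi_1=x^k$. The left side of \eqref{eq:Kstar} is at most $J_k(N^{1/k})$, which proves Hypothesis $K^*$. Since $\sum_{n\le N}r_{k,k}(n)\gg N$, the rest of (i) follows by Cauchy--Schwarz.

For (ii), put $P=n^{1/k}$ and $f(\alpha)=\sum_{1\le x\le P}e(\alpha x^k)$, so that $r_{s,k}(n)=\int_0^1f(\alpha)^se(-n\alpha)\,d\alpha$. Take the major arcs of \cite[\S4.4]{Vaughan}. For $s\ge\max(5,k+1)$ they contribute the stated main term, with a power saving in the error \cite[Theorem 4.4]{Vaughan}. On the minor arcs $\mathfrak m$, Weyl's inequality gives $f(\alpha)\ll P^{1-2^{1-k}+\eps}$. Hence for $s\ge2k+1$,
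\[
\int_{\mathfrak m}|f|^s\,d\alpha\le J_k(P)\sup_{\mathfrak m}|f|^{s-2k}\ll P^{s-k-2^{1-k}+\eps}.
\]

For (iii), we have $\mathfrak S_{s,k}(n)\gg1$ when $s\ge4k$ if $k$ is a power of $2$, and when $s\ge3k/2$ otherwise \cite[Theorem 4.6]{Vaughan}. The upper bounds now follow from (ii). The lower bound $G(k)\ge4k$ for powers of $2$ is the classical congruence obstruction \cite[Chapter XXI]{HW}. \qed

\begin{thebibliography}{99}

\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013), 201--248.

\bibitem{Bourgain} J. Bourgain, \emph{On the Vinogradov mean value}, Proc. Steklov Inst. Math. 296 (2017), 30--40.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016), 633--682.

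\bibitem{CD} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.

\bibitem{Davidson} M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, arXiv:2611.38306.

\bibitem{Gallagher} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971), 77--81.

\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES 28 (1966).

\bibitem{HL} G. H. Hardy and J. E. Littlewood, \emph{Some problems of `Partitio Numerorum' (VI): Further researches in Waring's problem}, Math. Z. 23 (1925), 1--37.

\bibitem{HW} G. H. Hardy and E. M. Wright, \emph{An introduction to the theory of numbers}, 5th ed., Oxford University Press, 1979.

\bibitem{HaseLiu} M. Hase-Liu, \emph{The asymptotic in Waring's problem over function fields beyond twice the degree}, arXiv:2609.11888.

\bibitem{HB98} D. R. Heath-Brown, \emph{The circle method and diagonal cubic forms}, Phil. Trans. R. Soc. Lond. A 356 (1998), 673--699.

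\bibitem{Heintz} J. Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. 24 (1983), 239--277.

\bibitem{Hooley} C. Hooley, \emph{On Hypothesis $K^*$ in Waring's problem}, in: Sieve methods, exponential sums, and their applications in number theory, Cambridge University Press, 1997, 175--185.

\bibitem{JLR} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Finding large families of rational curves through Bend-and-Break}, arXiv:2608.27696.

\bibitem{Kollar} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{LW} L. H. Loomis and H. Whitney, \emph{An inequality related to the isoperimetric inequality}, Bull. Amer. Math. Soc. 55 (1949), 961--962.

\bibitem{Mahler} K. Mahler, \emph{Note on Hypothesis K of Hardy and Littlewood}, J. London Math. Soc. 11 (1936), 136--138.

\bibitem{McKinnon} D. McKinnon, \emph{Vojta's conjecture implies the Batyrev--Manin conjecture for K3 surfaces}, arXiv:1011.5825.

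\bibitem{Mori} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979), 593--606.

\bibitem{OAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, 11 December 2026, \texttt{github.com/openai/math}, revision 0a7d702ba75d.

\bibitem{Rad} A. Radomskii, \emph{Lattice points on short arcs and divisors in short intervals}, arXiv:2612.26799.

\bibitem{Sawin} W. Sawin, \emph{The asymptotic in Waring's problem over function fields via a singular locus in the circle method}, preprint, 2024.

\bibitem{Silverman} J. H. Silverman, \emph{Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups}, Monatsh. Math. 145 (2005), 333--350.

\bibitem{SV} K.-O. St\"ohr and J. F. Voloch, \emph{Weierstrass points and curves over finite fields}, Proc. London Math. Soc. 52 (1986), 1--19.

\bibitem{Vaughan} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.

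\bibitem{Vojta} P. Vojta, \emph{A more general $abc$ conjecture}, Int. Math. Res. Not. 1998, no. 21, 1103--1116.

\bibitem{W15} T. D. Wooley, \emph{Mean value estimates for odd cubic Weyl sums}, Bull. London Math. Soc. 47 (2015), 946--957.

\bibitem{W16} T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. 294 (2016), 532--561.

\bibitem{W19} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. 118 (2019), 942--1016.

\end{thebibliography}

\end{document}
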